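\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb, fullpage}

\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{remark}
\newtheorem{re}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\def\bC{\mathbb{C}}
\def\bP{\mathbb{P}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\cV{\mathcal{V}}
\def\Mbar{\overline{\mathcal{M}}}
\DeclareMathOperator{\rk}{rk}

\usepackage{hyperref}

\title{A Sharp Bound for the Number of Moduli of Fibred Surfaces,\\ with Applications to Surfaces of General Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
It is a classical problem to bound the number of moduli of an algebraic surface in terms of its genus.
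In this paper, we give the sharp bound for fibred surfaces of general type: a relatively minimal fibration $f$ of genus $g$ over a curve of genus $b$ has at most $7\chi_f+3g+3b-6$ moduli, with equality for Horikawa surfaces.
We then show that every surface of general type has at most $8\chi+c$ moduli, where $c$ is an absolute constant. This improves the bound $11\chi+K^2$ of Guerra--Pirola.
The second result rests on a local Torelli theorem for the periods of a $2$-form relative to its divisor, which may be non-reduced.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

A curve of genus $g\ge2$ depends on $3g-3$ moduli. No such formula exists for a minimal surface $S$ of general type, because $H^2(T_S)$ is usually nonzero. If $M$ is the dimension of a component of the moduli space through $S$, deformation theory gives only
$$
10\chi-2K^2\le M\le 10\chi-2K^2+h^0(\Omega^1_S\otimes K_S),
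$$
and the last term can be as large as the others.

The search for upper bounds goes back to Castelnuovo. Catanese \cite{Cat84} disproved Castelnuovo's bound for irregular surfaces. He also proved that $M\le 10\chi+3K^2+\mathrm{const}$ in general, and that $M\le 10\chi+q+1$ if $S$ has a smooth canonical curve. Guerra--Pirola \cite[Theorem~2.5.1]{GP08} improved the general bound to $M\le 11\chi+K^2$. Irregular surfaces were studied further by Reider \cite{Rei88} and by Sun \cite{Sun12}, who obtained $M\le 10\chi+K^2/2+4$ for $q>0$. In the other direction, Horikawa \cite{Hor76} found families with $7\chi+7$ moduli. These surfaces are fibred by curves of genus $2$.

We show that Horikawa's count is extremal for fibrations of every genus over every base, and we close most of the gap for arbitrary surfaces.

\subsection{Moduli of Fibred Surfaces}

Let $f:S\to B$ be a relatively minimal fibration with fibres of genus $g\ge2$ and base of genus $b$. Set
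$$
\chi_f:=\deg f_*\omega_{S/B}=\chi(\cO_S)-(g-1)(b-1).
$$
If $f$ is not isotrivial, Arakelov's rigidity theorem \cite{Ara71} bounds its number of moduli by $3b-3$ plus the number of singular fibres. The latter number is at most $12\chi_f-K_{S/B}^2$. However, the singular fibres cannot move independently, and in Section~\ref{sec:2} we estimate the number of conditions on their motion.

\begin{theorem}[Sharp Bound for Fibrations, see Section~\ref{sec:proofA}]\label{thm:A}
A family of relatively minimal fibrations $f:S\to B$, with $S$ of general type, has at most
$$
7\chi_f+3g+3b-6
$$
moduli. Equality occurs for arbitrarily large $\chi_f$.
\end{theorem}

There is no assumption on the singular fibres. The proof applies Xiao's method \cite{Xiao87}, introduced for the Hodge bundle, to the bundle of quadratic differentials vanishing at the nodes.

\subsection{Moduli of Surfaces of General Type}

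If the canonical map $\varphi$ of $S$ is generically finite, we set $d:=\deg\varphi\cdot\deg\varphi(S)$.

\begin{theorem}[General Bound, see Section~\ref{sec:proofB}]\label{thm:B}
There is an absolute constant $c$ such that every irreducible component of the moduli space of surfaces of general type has dimension
$$
M\le 8\chi+c.
$$
More precisely, let $S$ be a very general member of the component.
\begin{enumerate}
\item If $\varphi$ is generically finite and $d\ge 3p_g-7$, then $M\le 8\chi+8$. If moreover $d\ge 5p_g$, then $M\le 7\chi+4$.
\item In all other cases, $M\le 7\chi+c$.
\end{enumerate}
\end{theorem}

The main tool is Proposition~\ref{prop:torelli}, which detects deformations by the periods of a $2$-form relative to its divisor. The idea of using relative periods is familiar from period coordinates for abelian differentials, and from Usui's mixed period map \cite{Usui83}. Here we allow the canonical system to have an arbitrary fixed part. As a by-product, we obtain $M\le 10\chi+q$ whenever $p_g>0$, so that Catanese's smoothness hypothesis can be dropped.

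We do not determine the optimal coefficient of $\chi$ for arbitrary surfaces. Our results place it between $7$ and $8$. We expect it to be $7$, and only the range $3p_g-7\le d<5p_g$ remains to be treated.

\subsection{Plan of the Paper}

Section~\ref{sec:1} gathers the facts we need on vector bundles, semistable fibrations, and foliations.
In Section~\ref{sec:2}, we prove an inequality for semistable fibrations and deduce Theorem~\ref{thm:A}.
In Section~\ref{sec:3}, we study relative periods and the restriction of the cotangent bundle to canonical curves, and we prove Theorem~\ref{thm:B}.

\subsection*{Conventions and Notations}

All varieties are complex. We write $\chi$, $p_g$, $q$, $K^2$ for the usual invariants of a minimal surface of general type. Thus $p_g-q=\chi-1$ and $h^{1,1}=10\chi-K^2+2q$. We use the Noether and Bogomolov--Miyaoka--Yau inequalities $2p_g-4\le K^2\le 9\chi$.

A family of surfaces, or of fibrations, \emph{has $M$ moduli} if its base $T$ is irreducible of dimension $M$ and each isomorphism class occurs finitely many times. We freely replace $T$ by a dense open subset or a generically finite cover. In this way, any curve, blow-up, or fibration on a very general member extends over the family.

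\section{Preliminaries}\label{sec:1}

The material in this section is standard, or follows quickly from standard results.

\subsection{Vector Bundles on Curves}

For a vector bundle $\cV$ on a smooth projective curve, let $\deg^+\cV\ge0$ be the maximal degree of a subsheaf. It is the degree of the part of the Harder--Narasimhan filtration with positive slopes. We have
\begin{equation}\label{eq:degplus}
\deg^+\cV^\vee=\deg^+\cV-\deg\cV,\qquad h^0(\cV)\le\deg^+\cV+\rk\cV .
\end{equation}
The inequality holds because $h^0\le\deg+\rk$ for the subsheaf generated by global sections.

\begin{theorem}[Green, {\cite[Theorem~4.e.1]{Green84}}]\label{thm:green}
Let $A$ and $A'$ be line bundles on a smooth projective curve, and let $U\subset H^0(A)$ be base point free. If $h^1(A'\otimes A^{-1})\le\dim U-2$, then $U\otimes H^0(A')\to H^0(A\otimes A')$ is surjective.
\end{theorem}

\subsection{Semistable Fibrations}\label{sec:semistable}

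Let $f:X\to B$ be a relatively minimal semistable fibration of genus $g\ge2$, with $X$ smooth and general fibre $F$. Set $\omega:=\omega_{X/B}$, $\kappa:=\omega\cdot\omega$, and $\lambda:=\deg f_*\omega$. Let $\delta$ be the number of nodes in the fibres. We use the following facts; see \cite{ACG11, HM98}.
\begin{enumerate}
\item[(a)] The line bundle $\omega$ and the vector bundle $f_*\omega^{\otimes2}$ are nef, and $\deg f_*\omega^{\otimes 2}=\kappa+\lambda$.
\item[(b)] We have $\delta=12\lambda-\kappa$, and the slope inequality $\kappa\ge(4-4/g)\lambda$ holds \cite{Xiao87}.
\item[(c)] The bundle $f_*\omega^{\otimes2}$ is the pullback of the logarithmic cotangent bundle of the stack $\Mbar_g$. The residue along a branch of the boundary is evaluation at the corresponding node.
\item[(d)] If $g=2$, there are exactly $\kappa-2\lambda$ separating nodes. The Weierstrass divisor of $\Mbar_{2,1}$ has class $3\psi-\lambda-\delta_1$. It pulls back to an effective divisor
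$$R\equiv 3\omega-(\kappa-\lambda)F$$
on $X$, which cuts out the six Weierstrass points on $F$ and contains the node of every irreducible one-nodal fibre.
\end{enumerate}

\begin{lemma}\label{lem:conductor}
Let $f:S\to B$ be a relatively minimal fibration of genus $g\ge2$ with $s$ non-semistable fibres. Let $B'\to B$ be a Galois cover of degree $n$ over which $f$ has a semistable model $f':X\to B'$, with invariant $\lambda$. Then $\chi_f\ge\lambda/n+s/6$.
\end{lemma}

\begin{proof}
Let $p\in B'$ have ramification index $m$. Choose a coordinate $x$ at $p$ and a local frame $e_1,\dots,e_g$ of $f'_*\omega$ on which a generator of the stabilizer acts by $\zeta=e^{2\pi i/m}$ and by $\zeta^{a_j}$, respectively, where $0\le a_j<m$. Holomorphic $2$-forms on $S$ are the invariant holomorphic $2$-forms on $X$. Hence $f_*\omega_{S/B}$ is locally generated by the $x^{-a_j}e_j$, and the image of $p$ contributes $\sum_j a_j/m\ge0$ to $\chi_f-\lambda/n$.

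Suppose that all $a_j$ vanish. Then the stabilizer acts trivially on the generalized Jacobian of the stable fibre, and hence on the stable fibre itself \cite[Theorem~1.13]{DM69}. The stable model therefore descends to $B$ near the image of $p$, and the fibre of $f$ is semistable.

Otherwise, some $\zeta^{a_j}$ has order $k\ge2$. The action on the generalized Jacobian preserves its integral homology. So every primitive $k$-th root of unity, or its conjugate, is among the $\zeta^{a_j}$. Now $[k/6,k/2]$ contains an integer prime to $k$: take $1$ if $k\le6$, and one of $(k-1)/2$, $k/2-1$, $k/2-2$ if $k>6$. Thus $\sum_ja_j/m\ge1/6$.
\end{proof}

\begin{re}
These local contributions are studied in detail by Lu--Tan \cite{LT13}.
\end{re}

\subsection{Foliations}

\begin{lemma}\label{lem:foliation}
Let $\cF$ be a foliation on a smooth projective surface $Y$ of general type. If $L$ is a nef divisor such that $K_Y-L$ is effective, then $K_\cF\cdot L\ge L^2/2$.
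\end{lemma}

\begin{proof}
Blowing up and pulling back $L$ changes neither side. So by Seidenberg's theorem, we may assume that $\cF$ has reduced singularities. Let $\rho:Y\to Y_0$ be the contraction to a relatively minimal model $\cF_0$; then $K_\cF-\rho^*K_{\cF_0}$ is effective. By Miyaoka's theorem, $K_{\cF_0}$ is pseudoeffective, so it has a Zariski decomposition $P+N$. By McQuillan's theorem, $N$ has coefficients less than $1$, and its support $N_0$ is a disjoint union of chains of smooth invariant rational curves. See \cite[Chapters~1, 5, 7, 8]{Bru15} for these results.

Since $N_0$ is invariant, the line bundle $K_{Y_0}-K_{\cF_0}+N_0$ is a subsheaf of $\Omega^1_{Y_0}(\log N_0)$. By Bogomolov--Sommese vanishing, it is not big. Hence neither $K_{Y_0}-P$ nor $L-\rho^*P$ is big.

If $\rho^*P\cdot L<L^2/2$, then $(L-\rho^*P)^2>0$ and $(L-\rho^*P)\cdot L>0$, which would make $L-\rho^*P$ big. Therefore $K_\cF\cdot L\ge\rho^*P\cdot L\ge L^2/2$.
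\end{proof}

\section{Moduli of Fibred Surfaces}\label{sec:2}

In this section, we prove Theorem~\ref{thm:A}. Sections~\ref{sec:quad}--\ref{sec:genus2} concern semistable fibrations, and Section~\ref{sec:proofA} reduces the general case to them.

\subsection{Quadratic Differentials Vanishing at Nodes}\label{sec:quad}

We keep the notation of Section~\ref{sec:semistable}. Let $Z\subset X$ be a set of $z$ nodes, each of which is the only singular point of its fibre. Set
$$
\cQ:=f_*(\omega^{\otimes 2}\otimes I_Z),\qquad h:=\deg^+\cQ.
$$
The bicanonical system of a stable curve is base point free, so $\deg\cQ=\kappa+\lambda-z$.

\begin{proposition}[Main Inequality]\label{prop:main}
We have $\deg^+\cQ^\vee+(\delta-z)/2\le7\lambda$.
\end{proposition}

By (\ref{eq:degplus}) and (b), the proposition is equivalent to
\begin{equation}\label{eq:star}
2h+z\le3\kappa+4\lambda .
\end{equation}
If $h=0$, this follows from $z\le 12\lambda-\kappa$ and $\kappa\ge2\lambda$. Since $f_*\omega^{\otimes2}$ is nef, we have $h\le\kappa+\lambda$, so (\ref{eq:star}) also holds if $z\le\kappa+2\lambda$. We may therefore assume that
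\begin{equation}\label{eq:assume}
h>0,\qquad \kappa+2\lambda<z\le12\lambda-\kappa,\qquad\text{and hence}\qquad 0<\kappa<5\lambda.
\end{equation}

Let $\cQ_1\subset\dots\subset\cQ_l$ be the part of the Harder--Narasimhan filtration of $\cQ$ with positive slopes $\mu_1>\dots>\mu_l>0$. Set $r_i:=\rk\cQ_i$ and $\mu_{l+1}:=0$, so that
$$h=\sum_{i=1}^l r_i(\mu_i-\mu_{i+1}).$$
The image of $f^*\cQ_i\to\omega^{\otimes2}$ has the form $\omega^{\otimes2}(-\Phi_i)\otimes J_i$, where $\Phi_i$ is an effective divisor and $J_i$ is an ideal of finite colength. Every point of $Z$ lies on $\Phi_i$ or is a zero of $J_i$.

Choose a smooth blow-up of $X$ on which $I_Z$ and all $J_i$ become invertible; we omit pullbacks from the notation. The images above become line bundles $\Lambda_1\subset\dots\subset\Lambda_l$. Since $\Lambda_i$ is a quotient of a bundle pulled back from $B$ with minimal slope $\mu_i$, the class $\Lambda_i-tF$ is nef for $t\le\mu_i$ \cite{Xiao87}. Intersecting with $\omega$ gives
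\begin{equation}\label{eq:mu}
(2g-2)\mu_1\le\omega\cdot\Lambda_1\le\omega\cdot\Lambda_l\le2\kappa .
\end{equation}

\begin{lemma}\label{lem:count}
Let $\Gamma\subset X$ be an irreducible curve. If $\Gamma$ is vertical, then $\#(Z\cap\Gamma)\le\omega\cdot\Gamma$. If $\Gamma$ is horizontal and $\omega\cdot\Gamma\le\kappa$, then $\#(Z\cap\Gamma)\le2\,\omega\cdot\Gamma$.
\end{lemma}

\begin{proof}
A vertical curve meeting $Z$ is a component of a stable one-nodal fibre. It contains one point of $Z$ and has positive $\omega$-degree.

If $\Gamma$ is horizontal, its normalization is ramified over $B$ at every point above $Z$. The Riemann--Hurwitz and adjunction formulas give $\#(Z\cap\Gamma)\le\omega\cdot\Gamma+\Gamma^2$. By the Hodge index theorem, $\Gamma^2\le(\omega\cdot\Gamma)^2/\kappa\le\omega\cdot\Gamma$.
\end{proof}

\begin{lemma}\label{lem:square}
If $\omega\cdot\Lambda_i\ge\kappa$ and $0\le t\le\mu_i$, then $(\Lambda_i-tF)^2\le4\kappa-(4g-4)t-z$.
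\end{lemma}

\begin{proof}
The pushforward $\overline N:=2\omega-\Phi_i-tF$ of $\Lambda_i-tF$ to $X$ is nef. Hence
$$
\overline N^2\le2\,\omega\cdot\overline N=4\kappa-2\,\omega\cdot\Phi_i-(4g-4)t .
$$
The points of $Z\setminus\Phi_i$ are zeros of $J_i$, so $(\Lambda_i-tF)^2\le\overline N^2-\#(Z\setminus\Phi_i)$. Finally, $\omega\cdot\Phi_i=2\kappa-\omega\cdot\Lambda_i\le\kappa$. So Lemma~\ref{lem:count} applies to every component of $\Phi_i$, and gives $\#(Z\cap\Phi_i)\le2\,\omega\cdot\Phi_i$.
\end{proof}

\begin{lemma}\label{lem:xiao}
If $r_l\ge2$, then $h\le\frac38\Lambda_l^2+\frac12\mu_1$.
\end{lemma}

\begin{proof}
Set $\Lambda_{l+1}:=\Lambda_l$, $N_i:=\Lambda_i-\mu_iF$, and $d_i:=\Lambda_i\cdot F$. The $N_i$ are nef, and $N_{i+1}-N_i-(\mu_i-\mu_{i+1})F$ is effective. Hence $N_{i+1}^2-N_i^2\ge(d_i+d_{i+1})(\mu_i-\mu_{i+1})$. Summing over $i$, we obtain Xiao's inequality
$$
\Lambda_l^2\ge\sum_{i=1}^l(d_i+d_{i+1})(\mu_i-\mu_{i+1}).
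$$
It suffices to show that $r_i\le\frac38(d_i+d_{i+1})+\frac12$ for each $i$.

By Clifford's theorem and Riemann--Roch, $d_i\ge\min(2r_i-2,\,r_i+g-1)$. If $r_i\ge3$, then $r_i\le 3g-3$ gives $d_{i+1}\ge d_i\ge\frac43r_i$. If $r_i=2$, then $d_{i+1}\ge d_i\ge2$. If $r_i=1$, then $i<l$ and $d_{i+1}\ge2$. The claim follows in each case.
\end{proof}

\subsection{Fibres of Genus at Least Three}

\begin{proof}[Proof of Proposition~\ref{prop:main} for $g\ge3$]
Here $\kappa\ge\frac83\lambda$. If $h\le\kappa/2$, then $2h+z\le12\lambda\le3\kappa+4\lambda$. So assume that $h>\kappa/2$.

By (\ref{eq:mu}), $\mu_1\le\kappa/2<h$. Hence $r_l\ge2$, and Lemma~\ref{lem:xiao} applies. Suppose that $\omega\cdot\Lambda_l\le\kappa$. Then $\Lambda_l^2\le\kappa$ by the Hodge index theorem and $\mu_1\le\kappa/4$ by (\ref{eq:mu}), so $h\le\kappa/2$, a contradiction. Thus Lemma~\ref{lem:square} gives $\Lambda_l^2\le4\kappa-z$, and
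$$
2h+z\le3\kappa+\tfrac14(z+4\mu_1).
$$

It remains to show that $z+4\mu_1\le16\lambda$. If $4\mu_1\le\kappa$, this follows from $z+\kappa\le12\lambda$. Otherwise $\omega\cdot\Lambda_1\ge\kappa$ by (\ref{eq:mu}), and Lemma~\ref{lem:square} with $i=1$ and $t=\mu_1$ gives $z+8\mu_1\le4\kappa$. By (\ref{eq:assume}),
\[
z+4\mu_1\le2\kappa+\tfrac12z\le\tfrac32\kappa+6\lambda<16\lambda. \qedhere
\]
\end{proof}

\subsection{Fibres of Genus Two}\label{sec:genus2}

\begin{proof}[Proof of Proposition~\ref{prop:main} for $g=2$]
If $r_l=3$, then $h=\kappa+\lambda-z$ and (\ref{eq:star}) is clear. Otherwise $h\le2\mu_1$, and it suffices to prove that
\begin{equation}\label{eq:g2}
z+4\mu_1\le3\kappa+4\lambda .
\end{equation}
Every bicanonical divisor on $F$ is a sum of two canonical divisors. So the base divisor $\Phi_1|_F$ is a sum of at most two canonical divisors. We may thus write $\Phi_1=2W+\Phi'$, where $W$ is horizontal and supported on $R$, no horizontal component of $\Phi'$ lies in $R$, and $W\cdot F\le2$.

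\textbf{Case 1: $W\cdot F=2$.} Then $r_1=1$, so $\Phi_1\equiv2\omega-\mu_1F$ contains $Z$, and $\Phi'$ is vertical. Since $\omega\cdot W\le\kappa$, Lemma~\ref{lem:count} gives
$$z\le2\,\omega\cdot W+\omega\cdot\Phi'=2\kappa-2\mu_1.$$
As $z>\kappa$, we get $2\mu_1<\kappa$. Hence $z+4\mu_1\le2\kappa+2\mu_1<3\kappa$.

\textbf{Case 2: $W\cdot F\le1$.} Then $W$ is zero or a section, so it is disjoint from $Z$. Let $Z_0\subset Z$ be the set of non-separating nodes. By (d), $Z_0\subset R$ and $z\le\#Z_0+\kappa-2\lambda$.

Set $N:=\Lambda_1-\mu_1F$. For $p\in Z_0\setminus\Phi_1$, let $E_p$ be the divisor defined by the maximal ideal of $p$ on the blow-up. Then $E_p\cdot N\ge1$, because $p$ is a zero of $J_1$. Since $R-\sum_p E_p$ is effective and $N$ is nef, we get $\#(Z_0\setminus\Phi_1)\le R\cdot N$.

Each component $\Gamma$ of $\Phi'$ satisfies $\#(Z_0\cap\Gamma)\le R\cdot\Gamma$. For horizontal $\Gamma$, this holds because $\Gamma\not\subset R$. For vertical $\Gamma$, it follows from $R\cdot\Gamma=3\,\omega\cdot\Gamma$ and Lemma~\ref{lem:count}. Therefore
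$$
\#Z_0\le R\cdot(N+\Phi')=R\cdot(2\omega-\mu_1F-2W)=2\kappa+4\lambda-6\mu_1-2R\cdot W .
$$
If $W$ is a section, then $R\cdot W=3\,\omega\cdot W-(\kappa-\lambda)$. Also $R\cdot W\ge W^2=-\omega\cdot W$, since $W$ has multiplicity one in $R$. Together these give $4R\cdot W\ge-(\kappa-\lambda)$, which also holds for $W=0$. Thus
$$
z\le3\kappa+2\lambda-6\mu_1+\tfrac12(\kappa-\lambda).
$$
Since $\kappa<5\lambda$ and $\mu_1>0$, this implies (\ref{eq:g2}).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}\label{sec:proofA}

Consider a family of fibrations with $M$ moduli. We divide the singular values of a general member into three sets:
\begin{itemize}
\item $\Delta_1$, where the fibre is semistable with exactly one node;
\item $\Delta_2$, where the fibre is semistable with at least two nodes;
\item $\Delta_3$, where the fibre is not semistable.
\end{itemize}
Set $s_i:=\#\Delta_i$. We may assume that the singular values form disjoint sections over the base of the family.

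\textbf{Step 1: fixing the base curve.} Mark three more general points on $B$. Since $S$ has finitely many automorphisms, the marked fibrations have $M+3$ moduli. The curve $B$, marked by these three points and by $\Delta_2\cup\Delta_3$, depends on at most $3b+s_2+s_3$ moduli. So there is a subfamily over a smooth base $T$, with
\begin{equation}\label{eq:dimT}
\dim T\ge M+3-3b-s_2-s_3,
\end{equation}
in which the marked curve is constant.

Choose a Galois cover $\nu:B'\to B$, with group $G$ of order $n$, over which the fibrations acquire semistable reduction. We may take it to be branched only at $\Delta_3$ and at the three extra points. After shrinking $T$, the stable models give a morphism $\phi:B'\times T\to\Mbar_g$. Let $X\to B'$ be the semistable model at a general point $t\in T$, and let $Z$ be the set of its nodes over $\Delta_1$. Then $\delta-z\ge2ns_2$.

\textbf{Step 2: tangent vectors.} Differentiating $\phi$ along $T$ gives a linear map
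$$
T_tT\longrightarrow H^0(B',\phi_t^*T_{\Mbar_g})^G .
$$
Only finitely many fibrations over $B$ have given singular values and a given moduli map. So this linear map is injective, by generic smoothness.

Away from $\nu^{-1}(\Delta_1)$, the points at which $\phi_t$ meets the boundary do not move with $t$. Near such a point, the equation of a boundary branch pulls back to a unit times a power of a local coordinate of $B'$. Hence the derivatives of $\phi$ along $T$ are logarithmic vector fields there. Over $\Delta_1$, the map $\phi_t$ is transverse to the boundary. By (c), the bundle $\cQ$ equals $\phi_t^*\Omega^1_{\Mbar_g}$ near $\nu^{-1}(\Delta_1)$, and equals the pullback of the logarithmic cotangent bundle elsewhere. We conclude that
$$T_tT\subset H^0(B',\cQ^\vee)^G=H^0(B,\cV),\qquad \cV:=(\nu_*\cQ^\vee)^G.$$

\textbf{Step 3: the count.} The bundle $\cV$ has rank $3g-3$, and $\nu^*\cV\subset\cQ^\vee$. By (\ref{eq:degplus}) and Proposition~\ref{prop:main},
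$$
\dim T\le\tfrac1n\deg^+\cQ^\vee+3g-3\le\tfrac{7\lambda}{n}-s_2+3g-3 .
$$
With (\ref{eq:dimT}) and Lemma~\ref{lem:conductor}, this yields
$$
M\le\tfrac{7\lambda}n+s_3+3g+3b-6\le7\chi_f+3g+3b-6 .
$$
The statement on equality follows from the next example. \qed

\begin{example}[Horikawa Surfaces, \cite{Hor76}]
Let $a\ge3$, and let $S$ be the double cover of $\bP^1\times\bP^1$ branched along a smooth curve of bidegree $(6,2a)$. It is a minimal surface of general type with $\chi=2a-1$, and it carries a fibration with $g=2$, $b=0$, and $\chi_f=2a$. These surfaces have
$$7(2a+1)-1-6=14a=7\chi_f+3g+3b-6=7\chi+7$$
moduli. $\blacksquare$
\end{example}

\begin{corollary}\label{cor:b2}
A family of minimal surfaces of general type fibred over curves of genus $b\ge2$ has at most $7\chi-1$ moduli.
\end{corollary}

\begin{proof}
Set $x:=g-1\ge1$ and $y:=b-1\ge1$. Theorem~\ref{thm:A} gives $M\le7\chi-7xy+3x+3y\le7\chi-1$.
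\end{proof}

\begin{re}
Equality holds in Corollary~\ref{cor:b2} for products of two curves of genus $2$.
\end{re}

\section{Moduli of Surfaces of General Type}\label{sec:3}

In this section, we bound the number of moduli using a general canonical divisor, and we combine the result with Theorem~\ref{thm:A}.

We fix the following notation. Consider a family of minimal surfaces of general type with $p_g>0$ and with $M$ moduli, over a smooth base $T$. Let $S$ be the member at a very general point $t$. The Kodaira--Spencer map $T_tT\to H^1(T_S)$ is injective.

Let $\pi:S'\to S$ be a sequence of blow-ups over the base locus of $|K_S|$ such that $|K_{S'}|=|L|+\Phi$, where $|L|$ is base point free and the fixed part $\Phi$ has simple normal crossings support. We may assume that $\pi$ and this decomposition extend over $T$. Let $\sigma\in H^0(K_{S'})$ be general, with divisor
$$K':=C+\Phi,\qquad C\in|L|.$$
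Then $C$ is smooth, and the support $D=\bigcup_kD_k$ of $K'$ is a simple normal crossings divisor. Let $K$ be the divisor of $\sigma$ on $S$. The divisor $\pi^*K\le K'$ is nef and big, and its support is $D$.

\subsection{Relative Periods}

Define the sheaf $\Omega^1_{S',D}$ by the exact sequence
\begin{equation}\label{eq:rel}
0\longrightarrow\Omega^1_{S',D}\longrightarrow\Omega^1_{S'}\longrightarrow\bigoplus_k\omega_{D_k}\longrightarrow0 .
\end{equation}
Contraction with $\sigma$ identifies $T_{S'}$ with the subsheaf $\Omega^1_{S'}(-K')\subset\Omega^1_{S',D}$.

\begin{proposition}[Local Torelli Theorem for Relative Periods]\label{prop:torelli}
The composition
$$T_tT\longrightarrow H^1(T_{S'})\overset{\sigma}{\longrightarrow}H^1(\Omega^1_{S',D})$$
is injective.
\end{proposition}

\begin{proof}
Cover $S'$ by small coordinate polydiscs, in each of which $D\subset\{xy=0\}$ and $C\subset\{x=0\}$. Given $\xi\in T_tT$, choose local lifts $v_i$ of $\xi$ to the total space that are tangent to the components of the relative fixed divisor. Then $\xi_{ij}:=v_j-v_i$ is a Kodaira--Spencer cocycle.

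Extend $\sigma$ to a relative $2$-form, and let $\tau_i$ be its Lie derivative along $v_i$. The extension vanishes on the relative fixed divisor, so $\tau_i$ vanishes on $\Phi$. By Cartan's formula, $d(\iota_{\xi_{ij}}\sigma)=\tau_j-\tau_i$.

Suppose that $\iota_{\xi_{ij}}\sigma=\eta_j-\eta_i$ for local sections $\eta_i$ of $\Omega^1_{S',D}$. The forms $d\eta_i-\tau_i$ glue to a global $2$-form, which must vanish on $\Phi$. Hence $d\eta_i=a_i\,dx\wedge dy$ vanishes on $\Phi$. Set
$$\theta_i:=\Big(\int_0^xa_i\,dx\Big)dy.$$
Then $d\theta_i=d\eta_i$. Integration gains a factor $x$, so $\theta_i$ is a section of $\Omega^1_{S'}(-K')$. Write $\eta_i-\theta_i=dH_i$. Since $dH_i$ pulls back to zero on the components of $D$, we may choose $H_i$ to vanish on $D$.

The function $H_j-H_i$ vanishes on $D$, and its differential is divisible by the equation of $K'$. So it vanishes on $K'+D$. Thus the $H_i$ define a global section $H$ of $\cO_{\pi^*K+D}$ that vanishes on $D$. Consider the exact sequence
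$$
0\longrightarrow\cO_D(-\pi^*K)\longrightarrow\cO_{\pi^*K+D}\longrightarrow\cO_{\pi^*K}\longrightarrow0 .
$$
By Ramanujam's vanishing theorem, $H^1(\cO_{S'}(-\pi^*K))=0$, so $H^0(\cO_{\pi^*K})=\bC$. In particular, $D$ is connected. As $\pi^*K$ is nef and has positive degree on the reduced curve $D$, we also have $H^0(\cO_D(-\pi^*K))=0$. Hence $H=0$.

Away from the exceptional locus of $\pi$, each $H_i$ therefore vanishes on $K'+D$. There we can write $\eta_i=\iota_{w_i}\sigma$ with $w_i$ a holomorphic vector field, and $\xi_{ij}=w_j-w_i$. So the Kodaira--Spencer class of $\xi$ in $H^1(T_S)$ vanishes on the complement of a finite set. By Hartogs' theorem it is zero, and hence $\xi=0$.
\end{proof}

Let $U\subset H^0(\omega_C)$ be the image of $H^0(\Omega^1_{S'}|_C)$. Set $u:=\dim U$ and $\gamma:=h^0(\omega_C)$.

\begin{corollary}\label{cor:period}
We have $M\le10\chi+q-(\gamma-u)$. In particular, $M\le10\chi+q$.
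\end{corollary}

\begin{proof}
By (\ref{eq:rel}), the image of $T_tT$ in $H^1(\Omega^1_{S'})$ is orthogonal to every $D_k$. Hence it is orthogonal to $\pi^*K$ and to the exceptional curves of $\pi$, and its dimension is at most $h^{1,1}(S)-1$.

Suppose that $\xi$ maps to zero in $H^1(\Omega^1_{S'})$, so that $\iota_{\xi_{ij}}\sigma=\eta_j-\eta_i$ for holomorphic $1$-forms $\eta_i$. These forms glue to a section of $\Omega^1_{S'}|_D$. So the class of $\xi$ in $H^1(\Omega^1_{S',D})$ lies in the image of
$$U\oplus\bigoplus_{D_k\subset\Phi}H^0(\omega_{D_k})$$
under the connecting map of (\ref{eq:rel}).

This space contains the image of $H^0(\Omega^1_{S'})$, which the connecting map kills. That image has dimension $q$. Indeed, otherwise a nonconstant map from $S'$ to a quotient of its Albanese variety would contract $D$, which is impossible since $D$ supports a nef and big divisor.

Finally, the exceptional curves are rational, and the other $D_k$ are the normalizations of the components of $K$. So the sum of the genera of all $D_k$ is at most $h^1(\cO_K)=K^2+1$. Proposition~\ref{prop:torelli} now gives
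\[
M\le\big(h^{1,1}(S)-1\big)+\big(K^2+1-\gamma+u-q\big)=10\chi+q-(\gamma-u).\qedhere
\]
\end{proof}

\subsection{The Cotangent Bundle along Canonical Curves}

In this subsection, we assume that the canonical map is generically finite. Then $C$ is irreducible of genus $\gamma$, and $d=C^2$. Since $K_{S'}\cdot C\ge d$, we have $d\le\gamma-1$. We also have
$$p_g-1\le h^0(L|_C)\le p_g-1+q,$$
so $d\ge2p_g-4$ by Clifford's theorem. Set $\cE:=\Omega^1_{S'}|_C$; its degree is $2\gamma-2-d\ge d$.

\begin{lemma}\label{lem:GM}
Every quotient line bundle of $\cE$ has degree at least $p_g-3$.
\end{lemma}

\begin{proof}
We follow the Grauert--M\"ulich argument, as in \cite{Fle84}. If $\cE$ is semistable, every quotient line bundle has degree at least $d/2\ge p_g-2$. Otherwise, let $0\to A\to\cE\to Q\to0$ be the Harder--Narasimhan sequence. It suffices to bound $\deg Q$.

Let $I\subset S'\times|L|$ be the incidence variety, which is a projective bundle over $S'$. As $C$ varies, the subbundles $A$ define a rational map over $S'$ from $I$ to the bundle of lines in $\Omega^1_{S'}$. Along a general $C$, its relative differential is a morphism $\cK\to A^{-1}\otimes Q$, where
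$$
\cK:=T_{I/S'}|_C=\ker\Big(\big(H^0(L)/\bC\sigma\big)\otimes\cO_C\longrightarrow L|_C\Big).
$$

If this morphism is zero, the rational map is constant on the fibres of $I\to S'$. It then defines a foliation $\cF$ on $S'$ with $Q=K_\cF|_C$, and $\deg Q\ge d/2$ by Lemma~\ref{lem:foliation}.

If it is nonzero, let $\cG$ be the quotient of $\cK^\vee$ by the saturation of $A\otimes Q^{-1}$. This bundle has rank $r:=p_g-3$, and
$$\deg\cG\le d-\deg A+\deg Q<d.$$
We claim that $\deg\cG\ge2r$; we may assume that $r>0$. The bundle $\cG$ is globally generated, so $r+1$ general sections generate it. Dualizing gives an exact sequence $0\to\cG^\vee\to\cO_C^{r+1}\to\det\cG\to0$. Since $H^0(\cG^\vee)\subset H^0(\cK)=0$, we obtain $h^0(\det\cG)\ge r+1$. The claim follows from Clifford's theorem.

Thus $\deg A-\deg Q\le d-2r$. As $\deg A+\deg Q\ge d$, we conclude that $\deg Q\ge r$.
\end{proof}

\begin{proposition}\label{prop:saving}
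We have
$$
\gamma-u\ge\min\Big(d-p_g-q+1,\ \tfrac12(d+p_g-3)\Big).
$$
\end{proposition}

\begin{proof}
We write $L$ for $L|_C$. If $u\le h^1(L)+1$, then Riemann--Roch gives
$$\gamma-u\ge d-h^0(L)\ge d-p_g-q+1.$$

Assume now that $u\ge h^1(L)+2$, and let $A\subset\omega_C$ be the subsheaf generated by $U$. By Serre duality, the class of the conormal sequence
$$0\longrightarrow L^{-1}\longrightarrow\cE\longrightarrow\omega_C\longrightarrow0$$
is a linear form $e$ on $H^0(\omega_C^{\otimes 2}\otimes L)$. The elements of $U$ lift to $\cE$, so $e$ vanishes on $U\cdot H^0(\omega_C\otimes L)$. We have
$$h^1(\omega_C\otimes L\otimes A^{-1})=h^0(A\otimes L^{-1})\le h^1(L)\le u-2.$$
By Theorem~\ref{thm:green}, $e$ therefore vanishes on $H^0(A\otimes\omega_C\otimes L)$. This means that the inclusion $A\subset\omega_C$ lifts to $\cE$.

By Lemma~\ref{lem:GM}, $\deg A\le(2\gamma-2-d)-(p_g-3)$. Clifford's theorem then gives
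\[
u\le\tfrac12\deg A+1\le\gamma-\tfrac12(d+p_g-3).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}\label{sec:proofB}

\textbf{Part (1).} By Corollary~\ref{cor:period} and Proposition~\ref{prop:saving},
$$
M\le\max\Big(10\chi+2q+p_g-1-d,\ \ 10\chi+q-\tfrac12(d+p_g-3)\Big).
$$
If $d\ge3p_g-7$, the two terms are at most $8\chi+8$ and $8\chi+7-q$. If $d\ge5p_g$, they are at most $6\chi+3$ and $7\chi+\frac92$. This proves (1).

\textbf{Part (2).} Surfaces with bounded $p_g$ have bounded $\chi$ and $K^2$, and hence a bounded number of moduli. So we may assume that $p_g$ is larger than a suitable absolute constant.

We claim that $S'$ has a fibration whose general fibre $F$ satisfies $L\cdot F\le24$. If the canonical image is a curve, the Stein factorization of the canonical map is such a fibration.

Otherwise, $d<3p_g-7$. The canonical map is not birational, since $d\le\gamma-1$ and Castelnuovo's genus bound would then give $d\ge3p_g-7$; see \cite[Section~5]{Bea79}. Its image has degree at least $p_g-2$, so the map has degree $2$. Let $\Sigma$ be a resolution of the image, and let $H\subset\Sigma$ be the preimage of a general hyperplane. Then $H^2=d/2<2(p_g-2)$, so $\cO_H(H)$ is non-special by Clifford's theorem. Thus $H$ has genus at most $H^2-p_g+2$, and
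$$
K_\Sigma\cdot H\le H^2-2p_g+2<-\tfrac13H^2 .
$$
By the Miyaoka--Mori theorem \cite[Theorem~5]{MM86}, a general point of $\Sigma$ lies on a rational curve of $H$-degree at most $4H^2/(-K_\Sigma\cdot H)<12$. Taking preimages, we find a covering family of irreducible curves $F\subset S'$ with $L\cdot F\le24$. The Hodge index theorem gives $0\le F^2\le24^2/d<1$. So $F^2=0$, and these curves are the fibres of a fibration. This proves the claim.

Let $b$ be the genus of the base of this fibration. If $b\ge2$, the fibration descends to $S$, and $M<7\chi$ by Corollary~\ref{cor:b2}.

Suppose that $b\le1$. Since $h^0(L|_F)\le25$, some member of $|L|$ contains $k:=\lfloor(p_g-1)/25\rfloor$ fibres. Hence
$$
k\,(\pi^*K\cdot F)\le K^2\le9\chi\le9(p_g+1),
$$
and $\pi^*K\cdot F\le226$ for large $p_g$. By the Hodge index theorem, $\pi(F)^2\le226^2/K^2<1$. So the fibration again descends to $S$, and its fibres have genus $g\le114$. Theorem~\ref{thm:A} gives
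$$
M\le7(\chi+g-1)+3g-3\le7\chi+1130 .
$$
This proves (2), and the bound $M\le8\chi+c$ follows from (1) and (2). \qed

\end{document}
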